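\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\ce}{\mathcal E}
\newcommand{\cq}{\mathcal Q}
\newcommand{\ZR}{\mathbb{R}}

\begin{document}

\title[Loomis--Whitney and Falconer's problem]{The Loomis--Whitney inequality and Falconer's distance set problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short proof that a compact subset of $\ZR^d$ of Hausdorff dimension greater than $d^2/(2d-1)$ has a distance set of positive measure. This is the threshold of Du and Zhang, and it contains the distance theorem of Du, Guth, Ou, Wang, Wilson and Zhang. The only inputs are Frostman's lemma, the Loomis--Whitney inequality and basic properties of the Fourier transform. The case that is usually treated by decoupling is handled by a telescoping sum.
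\end{abstract}

\maketitle

\section{Introduction} \label{sec:Intro}

This article gives an elementary proof of a known partial result on Falconer's problem. For a compact set $E\subset\ZR^d$ write
$$
\Delta(E):=\{|x-y|:x,y\in E\}\,,
$$
and let $\dim$ and $|\cdot|$ stand for Hausdorff dimension and Lebesgue measure. The problem goes back to \cite{F}.

\begin{conjecture}[Falconer]
If $d\geq 2$ and $E\subset\ZR^d$ is compact with $\dim(E)>\frac d2$, then $|\Delta(E)|>0$.
\end{conjecture}

Falconer obtained the threshold $\frac d2+\frac12$. Using Mattila's method \cite{M}, Wolff \cite{W99} and Erdo\u{g}an \cite{Erdg05} lowered it to $\frac d2+\frac13$. The main theorem of Du, Guth, Ou, Wang, Wilson and Zhang \cite[Theorem 1.2]{DGOWWZ} gives the threshold
\begin{equation} \label{eq:old}
1.8\quad (d=3),\qquad\quad \frac d2+\frac14+\frac{d+1}{4(2d+1)(d-1)}\quad (d\geq 4),
\end{equation}
and Du and Zhang \cite{DZ} then reached $\frac{d^2}{2d-1}$. Further improvements came in \cite{GIOW, DIOWZ, DORZ}. A recent preprint of OpenAI \cite{OAI} proves the full conjecture; see also the accounts in \cite{ILLLR, BIY}. Our purpose is a simpler proof of the following.

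\begin{theorem} \label{Falc}
If $d\geq 2$ and $E\subset\ZR^d$ is compact, then
$$
\dim(E)>\frac{d^2}{2d-1}=\frac d2+\frac14+\frac{1}{4(2d-1)}\quad\Longrightarrow\quad |\Delta(E)|>0.
$$
\end{theorem}

This threshold equals $1.8$ when $d=3$. For $d\geq4$ it is smaller than the one in \eqref{eq:old}, because $(2d+1)(d-1)<(2d-1)(d+1)$. So Theorem \ref{Falc} contains the main theorem of \cite{DGOWWZ} in every dimension.

We work directly with the distribution of the squared distances. After a translation and a dilation, $E$ lies in the ball of radius $1/2$ about the origin. Fix $\al$ with $\frac{d^2}{2d-1}<\al<\dim(E)$. Frostman's lemma (see \cite{M15}) provides a Borel probability measure $\mu$ on $E$ such that
\begin{equation} \label{eq:Frost}
\mu(B(x,r))\leq C_\mu r^\al,\quad \forall x\in\ZR^d,\quad\forall r>0.
\end{equation}
For Borel sets $A,B\subset E$, let $\nu_{A,B}$ be the image of $\mu|_A\times\mu|_B$ under the map $(x,y)\mapsto|x-y|^2$.

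Fix a real, even Schwartz function $\psi$ on $\ZR$ such that $\widehat\psi$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\psi_\rho(t)=\rho^{-1}\psi(t/\rho)$. Throughout, $m$ is a fixed integer, large in terms of $d$ and $\al$, and $L$ is any real number that is large in terms of $d$, $\al$ and $m$. We set
$$
R:=L^m,\qquad S:=\psi_{1/(RL)}-\psi_{1/R},\qquad I:=[-1,2],
$$
and measure the part of $\nu_{A,B}$ with frequencies between $R$ and $RL$ by
$$
T_L(A,B):=\|S*\nu_{A,B}\|_{L^1(I)}\,.
$$
A \emph{$\de$-plate} is the closed $\de$-neighborhood of an affine hyperplane. Let
$$
p_L(B):=\sup\{\mu(B\cap P): P\text{ is an $L^{-1}$-plate}\}.
$$
We will deduce Theorem \ref{Falc} from two estimates.

\begin{theorem} \label{thin}
If $A,B\subset E$ are Borel sets and $A$ lies in an $R^{-1}$-plate, then
$$
T_L(A,B)\lesssim L^{-2}.
$$
\end{theorem}

\begin{theorem} \label{general}
For all Borel sets $A,B\subset E$,
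$$
T_L(A,B)\lesssim L^{-2}+\mu(A)\,p_L(B).
$$
\end{theorem}

Roughly speaking, mass in a thin plate is harmless by Theorem \ref{thin}, and mass that avoids concentrating in thick plates is harmless by Theorem \ref{general}. What remains is mass that is flat at scale $L^{-1}$ but is no longer flat at scale $R^{-1}$. We bound its contribution by the drop of a bounded monotone function between these two scales, and the drops telescope.

\begin{remark}
The argument proves that $\nu_{E,E}$ is absolutely continuous. It does not give the weighted restriction estimates, the spherical average decay rates or the pinned corollaries of \cite{DGOWWZ, DZ}, and it does not reach the conjectured exponent.
\end{remark}

Several ingredients are adapted from earlier work. The division into a broad and a narrow case is due to Bourgain and Guth \cite{BG}, and our broad case has the same numerology as in \cite{DZ}, which is the closest earlier proof. Proposition \ref{LWcone} is a relative of the multilinear estimates of Bennett, Carbery and Tao \cite{BCT}, and its proof follows Guth's iteration of the Loomis--Whitney inequality \cite{G15}; see also Bejenaru \cite{Be}. The $L^2$ norms of pinned distance measures were studied by Peres and Schlag \cite{PS} and by Liu \cite{Liu}. Expanding such norms over perpendicular bisectors is familiar from the discrete problem, as in \cite{HLR}. Estimating one part of a distance measure in $L^1$ and the rest in $L^2$ comes from \cite{GIOW}. Heavy tubes or plates are treated separately in \cite{O, Ren, DORZ, OAI}. Gan, Liu and Wu \cite{GLW} showed that decoupling can be avoided in the planar theorem of \cite{GIOW}.

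To our knowledge two steps are new. The first is the telescoping inequality of Lemma \ref{tele}, which allows us to bound the narrow part trivially by its mass. The second is the direct application of the Loomis--Whitney inequality to pinned $L^2$ norms, regarded as functions of the pin, which removes the need for wave packets and stationary phase.

Section \ref{sec:Pre} reduces Theorem \ref{Falc} to Theorems \ref{thin} and \ref{general} and sets up the pinned $L^2$ norms. Section \ref{sec:LW} contains the form of the Loomis--Whitney inequality that we need. Theorem \ref{thin} is proved in Section \ref{sec:thin} and Theorem \ref{general} in Section \ref{sec:general}, which ends with a comparison with the other proofs.

\medskip
\noindent\textbf{List of Notations:}

Implicit constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $d,\al,m,C_\mu$ and the fixed auxiliary functions. They never depend on $L$ or on the sets $A,B$. The exponent in $L^{O(1)}$ depends on $d$ alone, and in particular not on $m$.

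We use $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}\,dx$ and call the support of $\widehat f$ the \emph{spectrum} of $f$. The symbol $*_i$ denotes convolution in the $i$-th variable only, and $|\xi|_\infty=\max_i|\xi_i|$.

\section{Preliminaries} \label{sec:Pre}

\subsection{Reduction to Theorems \ref{thin} and \ref{general}}

In this subsection we assume these two theorems. Note that $T_L$ is symmetric, and is subadditive under disjoint unions in each argument. Define
$$
\Phi(\de):=\sup\sum_i\mu(A_i)^2,
$$
where the supremum runs over finite families of pairwise disjoint Borel sets $A_i\subset E$, each of which lies in some $\de$-plate. Then $\Phi$ is nondecreasing and $0\leq\Phi\leq1$.

\begin{lemma} \label{tele}
We have $T_L(E,E)\lesssim L^{-1}+\Phi(L^{-1})-\Phi(R^{-1})$.
\end{lemma}

\begin{proof}
Take a family that attains $\Phi(R^{-1})$ up to an error $L^{-1}$, and delete its members of mass less than $L^{-1}$. The deletion lowers the sum of squares by at most $L^{-1}$. We are left with at most $L$ disjoint sets $A_i$, each in an $R^{-1}$-plate, such that
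\begin{equation} \label{eq:Ai}
\sum_i\mu(A_i)^2\geq\Phi(R^{-1})-2L^{-1}.
\end{equation}
Let $E_0=E\setminus\bigcup_iA_i$. By Theorem \ref{thin},
\begin{align*}
T_L(E,E)&\leq T_L(E_0,E_0)+\sum_i\big(T_L(A_i,E)+T_L(A_i,E_0)\big)\\
&\leq T_L(E_0,E_0)+O(L^{-1}).
\end{align*}

Next we remove thick plates greedily. Let $J=\lceil L\rceil$. For $j=1,\dots,J$ choose an $L^{-1}$-plate $P_j$ such that $B_j:=E_{j-1}\cap P_j$ has mass at least $\frac12p_L(E_{j-1})$, and put $E_j=E_{j-1}\setminus B_j$. Since $p_L(E_j)\leq p_L(E_{j-1})\leq2\mu(B_j)$, Theorem \ref{general} gives
\begin{align*}
T_L(E_{j-1},E_{j-1})&\leq T_L(E_j,E_j)+T_L(B_j,E_{j-1})+T_L(B_j,E_j)\\
&\leq T_L(E_j,E_j)+O\big(L^{-2}+\mu(B_j)^2\big).
\end{align*}
The $B_j$ are disjoint, so $p_L(E_J)\leq2\min_j\mu(B_j)\leq2L^{-1}$. Hence $T_L(E_J,E_J)\lesssim L^{-1}$, again by Theorem \ref{general}. Altogether,
$$
T_L(E,E)\lesssim L^{-1}+\sum_j\mu(B_j)^2.
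$$
The sets $A_i$ and $B_j$ together form an admissible family for $\Phi(L^{-1})$. Therefore $\sum_j\mu(B_j)^2\leq\Phi(L^{-1})-\sum_i\mu(A_i)^2$, and \eqref{eq:Ai} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Falc}]
Take $L_0$ large, and let $L_{n+1}=L_n^{1+1/m}$ and $R_n=L_n^m$. Then $R_{n+1}=R_nL_n$. Choose an integer $N$ with $(1+1/m)^N\geq m$, so that $L_{n+N}\geq R_n$. With $\nu=\nu_{E,E}$, Lemma \ref{tele} yields
\begin{align*}
\sum_{n\geq0}\big\|\psi_{1/R_{n+1}}*\nu-\psi_{1/R_n}*\nu\big\|_{L^1(I)}
&\lesssim\sum_{n\geq0}\Big(L_n^{-1}+\Phi(L_n^{-1})-\Phi(L_{n+N}^{-1})\Big)\\
&\leq\sum_{n\geq0}L_n^{-1}+N<\infty.
\end{align*}
Thus $\psi_{1/R_n}*\nu$ converges in $L^1(I)$. It also converges to $\nu$ as a distribution, and $\nu$ is supported in $[0,1]$, so $\nu$ has an integrable density. As $\nu$ is a probability measure on $\{t^2:t\in\Delta(E)\}$, this set has positive measure. Hence so does $\Delta(E)$.
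\end{proof}

\subsection{The locally constant property}

The function
$$
k(t):=\frac{t-\sin t}{t^3}=\frac14\int_{-1}^1(1-|r|)^2e^{irt}\,dr
$$
has spectrum $[-1,1]$ and satisfies $k(t)\sim(1+t^2)^{-1}$. Put
$$
k_\rho(t)=\rho^{-1}k(t/\rho),\qquad w_\rho(x)=k_\rho(x_1)\cdots k_\rho(x_d).
$$
Since $k_\rho$ is comparable to the Poisson kernel $\rho/(\rho^2+t^2)$, we have
\begin{equation} \label{eq:k}
k_\rho*k_{\rho'}\lesssim k_{\rho'}\quad\text{and}\quad k_\rho\lesssim(\rho'/\rho)\,k_{\rho'}\qquad\text{for }\rho\leq\rho'.
\end{equation}
Let $f\geq0$ be continuous and integrable on $\ZR^d$. We will use two facts.
\begin{itemize}
\item[(a)] The function $f*_ik_\rho$ changes by a bounded factor when $x_i$ changes by $O(\rho)$, and $f*w_\rho$ changes by a bounded factor when $x$ changes by $O(\rho)$.
\item[(b)] If the spectrum of $f$ lies in $\{|\xi_i|\leq1/\rho\}$, then $f\lesssim f*_ik_\rho$. If it lies in $\{|\xi|_\infty\leq1/\rho\}$, then $f\lesssim f*w_\rho$.
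\end{itemize}
Fact (a) holds because $k_\rho(t+O(\rho))\sim k_\rho(t)$. Fact (b) holds because $f=f*_i\psi_\rho$ and $|\psi|\lesssim k$.

\subsection{Pinned energies}

For a Borel set $B\subset E$ and a pin $x\in\ZR^d$, let
$$
u_B(x,t):=\int_BS(t-|x-y|^2)\,d\mu(y),\qquad \ce_B(x):=\int_\ZR u_B(x,t)^2\,dt.
$$
We have $S*\nu_{A,B}=\int_Au_B(x,\cdot)\,d\mu(x)$ and $\|S\|_1\lesssim1$. Therefore
\begin{gather}
T_L(A,B)\leq\int_A\|u_B(x,\cdot)\|_{L^1(I)}\,d\mu(x), \label{eq:pin}\\
\|u_B(x,\cdot)\|_{L^1(I)}\lesssim\min\big(\mu(B),\,\ce_B(x)^{1/2}\big). \label{eq:min}
\end{gather}
Let $K=S*S$. Expanding the square gives
\begin{equation} \label{eq:bis}
\ce_B(x)=\int_B\int_BK\big(\vp_{y,y'}(x)\big)\,d\mu(y)\,d\mu(y'),
\end{equation}
where
$$
\vp_{y,y'}(x):=|x-y|^2-|x-y'|^2=(y'-y)\cdot(2x-y-y').
$$
Note that $\vp_{y,y'}$ is an \emph{affine} function of $x$, which vanishes on the bisector of $y$ and $y'$. The kernel $K$ has spectrum in $\{R\leq|r|\leq2RL\}$, and $|K(t)|\leq C_NRL\,(1+R|t|)^{-N}$ for every $N$.

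Fix a strictly positive Schwartz function $\chi$ on $\ZR^d$ whose spectrum lies in $\{|\xi|\leq1/4\}$. For instance, convolve a Gaussian with $|g|^2$, where $g\neq0$ is a Schwartz function with spectrum in $\{|\xi|\leq 1/8\}$.

\begin{lemma} \label{slab}
Let $v\in\ZR^d$, $b\in\ZR$ and $G(z)=\chi(z)K(b+v\cdot z)$.
\begin{itemize}
\item[(i)] The spectrum of $G$ lies within distance $1/4$ of $\{rv:R\leq|r|\leq2RL\}$.
\item[(ii)] The integral $\int G$ is $O(RL)$, and it vanishes if $|v|>1/R$. The integral of $G$ over any hyperplane $\{z_d=h\}$ is $O(RL)$, and it vanishes if $|(v_1,\dots,v_{d-1})|>1/R$.
\item[(iii)] If $|t|\geq L/(2R)$ or $|z|\geq L^{1/2}$, then $\chi(z)|K(t)|\leq R^{-d}w_1(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from $G(z)=\frac1{2\pi}\int\widehat K(r)e^{irb}\,e^{irv\cdot z}\chi(z)\,dr$. The bounds in (ii) follow from $|K|\lesssim RL$. If $|v|>1/R$, then by (i) the spectrum of $G$ misses the origin, so $\int G=0$. The same reasoning applies on the hyperplane, because $\chi(\cdot,h)$ has spectrum in the ball of radius $1/4$ in $\ZR^{d-1}$. In (iii), the rapid decay of $K$ or of $\chi$ gives $\chi(z)|K(t)|\leq C_NRL^{1-N}w_1(z)$ for every $N$. Since $R=L^m$ and $L$ is large, the claim follows.
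\end{proof}

\section{A Loomis--Whitney inequality for functions\\ with spectrum in cones} \label{sec:LW}

The Loomis--Whitney inequality \cite{LW} states the following. If $Q\subset\ZR^d$ is an axis-parallel cube and each $H_i:Q\to[0,\infty)$ is measurable and independent of the $i$-th variable, then
\begin{equation} \label{eq:LW}
\frac1{|Q|}\int_Q\prod_{i=1}^dH_i^{\frac1{d-1}}\leq\prod_{i=1}^d\Big(\frac1{|Q|}\int_QH_i\Big)^{\frac1{d-1}}.
\end{equation}
We need a version in which the $i$-th function merely varies slowly in the $i$-th direction. Let
$$
\Gamma_i:=\big\{\xi\in\ZR^d:\ |\xi|_\infty\leq R,\ \ |\xi_i|\leq\max(1,|\xi|_\infty/L)\big\}.
$$

\begin{proposition} \label{LWcone}
For $1\leq i\leq d$, let $f_i\geq0$ be continuous and integrable, with spectrum in $\Gamma_i$. Then for every $\be>0$ the set $\{z:\min_if_i(z)\geq\be\}$ can be covered by
$$
\lesssim R^d\,\be^{-\frac d{d-1}}\prod_{i=1}^d\|f_i\|_1^{\frac1{d-1}}
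$$
cubes of side $1/R$.
\end{proposition}

\begin{proof}
Set
$$
\Lambda(\rho):=\int_{\ZR^d}\prod_{i=1}^d(f_i*w_\rho)^{\frac1{d-1}}.
$$
We claim that $\Lambda(\rho)\lesssim\Lambda(L\rho)$ whenever $L\rho\leq1$. The spectrum of $f_i*w_\rho$ lies in $\Gamma_i\cap\{|\xi|_\infty\leq1/\rho\}$, hence in $\{|\xi_i|\leq1/(L\rho)\}$. By (b),
$$
f_i*w_\rho\lesssim g_i:=(f_i*w_\rho)*_ik_{L\rho}\,.
$$
Consider the cube $Q_z=z+[0,L\rho]^d$. By (a), on $Q_z$ the function $g_i$ is comparable to one that is independent of the $i$-th variable. By \eqref{eq:k}, its average over $Q_z$ is $\lesssim(g_i*w_{L\rho})(z)\lesssim(f_i*w_{L\rho})(z)$. So \eqref{eq:LW} gives
$$
\frac1{|Q_z|}\int_{Q_z}\prod_i(f_i*w_\rho)^{\frac1{d-1}}\lesssim\prod_i(f_i*w_{L\rho})(z)^{\frac1{d-1}}.
$$
Integrating in $z$ proves the claim.

Apply the claim $m$ times, and then use the inequalities of H\"older and Young:
$$
\Lambda(1/R)\lesssim\Lambda(1)\leq\prod_i\|f_i*w_1\|_{d/(d-1)}^{\frac1{d-1}}\lesssim\prod_i\|f_i\|_1^{\frac1{d-1}}.
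$$
Finally, suppose that a lattice cube of side $1/R$ contains a point where $\min_if_i\geq\be$. By (b) and (a), every $f_i*w_{1/R}$ is $\gtrsim\be$ on the whole cube. Each such cube therefore contributes $\gtrsim R^{-d}\be^{d/(d-1)}$ to $\Lambda(1/R)$.
\end{proof}

\section{Pins in a thin plate:\\ proof of Theorem \ref{thin}} \label{sec:thin}

Write $x=(\bar x,x_d)\in\ZR^{d-1}\times\ZR$. After a rotation, $A\subset\{|x_d-h_0|\leq1/R\}$ for some $h_0$. Let $f=\chi\ce_B\geq 0$. By \eqref{eq:bis} and Lemma \ref{slab}(i), the spectrum of $f$ lies in $\{|\xi|\leq5RL\}$. Hence (b) and \eqref{eq:k} show that $\ce_B\lesssim f\lesssim L^d\,f*w_{1/R}$ on $E$.

Tile the plate by cubes of side $2/R$. Each has mass $\lesssim R^{-\al}$ and meets the hyperplane $\{x_d=h_0\}$ in a set of area $\sim R^{1-d}$. By (a),
\begin{equation} \label{eq:trace}
\begin{split}
\int_A\ce_B\,d\mu&\lesssim L^dR^{d-1-\al}\int(f*w_{1/R})(\bar x,h_0)\,d\bar x\\
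&\lesssim L^dR^{d-1-\al}\sup_{h\in\ZR}\int f(\bar x,h)\,d\bar x.
\end{split}
\end{equation}

Fix $h$, and expand the last integral over pairs $(y,y')$ by means of \eqref{eq:bis}. By Lemma \ref{slab}(ii), every pair contributes $O(RL)$, and only pairs with $|\bar y-\bar y'|\leq1/R$ contribute at all. For such a pair and $|\bar x|\leq L^{1/2}$,
$$
\Big|\vp_{y,y'}(\bar x,h)-\big((y_d-h)^2-(y'_d-h)^2\big)\Big|\leq\frac{2L^{1/2}+1}{R}\leq\frac L{2R}\,.
$$
By Lemma \ref{slab}(iii), the pair therefore contributes $O(R^{-d})$ unless
$$
\big|(y_d-h)^2-(y'_d-h)^2\big|\leq L/R.
$$
For fixed $y$, this condition confines $y_d'$ to two intervals of length $\lesssim(L/R)^{1/2}$. The remaining points $y'$ thus lie in $O((LR)^{1/2})$ balls of radius $1/R$, and \eqref{eq:Frost} gives
$$
\int f(\bar x,h)\,d\bar x\lesssim RL\,(LR)^{1/2}R^{-\al}+R^{-d}\lesssim L^{3/2}R^{3/2-\al}.
$$
Inserting this in \eqref{eq:trace}, we obtain
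$$
\int_A\ce_B\,d\mu\lesssim L^{d+3/2}R^{\,d+1/2-2\al}.
$$
The exponent of $R=L^m$ is negative, since $\al>\frac d2+\frac14$. So the right side is at most $L^{-4}$ once $m$ is large. Theorem \ref{thin} now follows from \eqref{eq:pin}, \eqref{eq:min} and the Cauchy--Schwarz inequality. \qed

\section{Pins in an arbitrary set:\\ proof of Theorem \ref{general}} \label{sec:general}

Let $\ell=L^{-d-3}$. Partition $\ZR^d$ into half-open lattice cubes of side $\ell$, and let $\cq$ be the collection of those that meet $E$. Then $\#\cq\lesssim\ell^{-d}$. Denote the center of a cube $\tau$ by $c_\tau$. We say that $\tau_1,\dots,\tau_d\in\cq$ are \emph{transversal from} $Q\in\cq$ if
$$
\big|\det(c_Q-c_{\tau_1},\dots,c_Q-c_{\tau_d})\big|\geq(2L)^{-d}.
$$

\subsection{The broad case}

Few pins see large energy from $d$ transversal cubes. The reason is that a bisector of two points of $\tau_i$ which passes near $Q$ is almost parallel to $c_Q-c_{\tau_i}$. By \eqref{eq:bis}, the function $\ce_{B\cap\tau_i}$ then varies slowly in this direction near $Q$.

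\begin{proposition} \label{broad}
Let $\tau_1,\dots,\tau_d$ be transversal from $Q$, and let $\be>0$. Then
$$
\mu\big\{x\in Q:\ \min_i\ce_{B\cap\tau_i}(x)\geq\be\big\}\lesssim L^{O(1)}\be^{-\frac d{d-1}}R^{-\sigma},
$$
where $\sigma:=\frac{(2d-1)\al-d^2}{d-1}>0$.
\end{proposition}

\begin{proof}
Let $M$ be the matrix whose $i$-th column is $c_Q-c_{\tau_i}$. Then $\|M\|\lesssim1$ and $\|M^{-1}\|\lesssim L^d$. Put $\la=L^{-3}$, and introduce coordinates $z$ by
$$
x(z)=c_Q+\la Mz.
$$
Since $\ell L^d=\la$, the points of $Q$ have $|z|\lesssim1$. We will apply Proposition \ref{LWcone} to small modifications $f_i$ of the nonnegative functions
$$
F_i(z):=\chi(z)\,\ce_{B\cap\tau_i}(x(z)).
$$

Fix $i$. For $y,y'\in B\cap\tau_i$ let
$$
a=2M^T(y'-y),\qquad z_0=\la^{-1}M^{-1}\Big(c_{\tau_i}-\frac{y+y'}2\Big).
$$
Then $|z_0|\lesssim1$ and $x(z)-\frac{y+y'}2=(c_Q-c_{\tau_i})+\la M(z+z_0)$. Consequently
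\begin{equation} \label{eq:phase}
\vp_{y,y'}(x(z))=a_i+\la\,a\cdot(z+z_0).
\end{equation}
Let $\Omega_i$ be the set of pairs $(y,y')\in(B\cap\tau_i)^2$ for which
\begin{equation} \label{eq:keep}
|a_i|\leq\la L|a|+L/R,
\end{equation}
and define
$$
f_i(z):=\chi(z)\iint_{\Omega_i}K\big(\vp_{y,y'}(x(z))\big)\,d\mu(y)\,d\mu(y')+R^{-d}w_1(z).
$$

\emph{Positivity.} If \eqref{eq:keep} fails and $|z|\leq L^{1/2}$, then \eqref{eq:phase} gives
$$
|\vp_{y,y'}(x(z))|\geq|a_i|/2\geq L/(2R).
$$
By Lemma \ref{slab}(iii), the omitted pairs contribute at most $R^{-d}w_1(z)$ in absolute value to $F_i(z)$, for every $z\in\ZR^d$. Hence
\begin{equation} \label{eq:sandwich}
0\leq F_i\leq f_i\leq F_i+2R^{-d}w_1.
\end{equation}

\emph{Spectrum.} By \eqref{eq:phase} and Lemma \ref{slab}(i), a pair in $\Omega_i$ produces only frequencies $\xi$ within distance $1/4$ of a point $\eta=r\la a$ with $|r|\leq2RL$. Such a point satisfies $|\eta|\lesssim RL^{-2}$ and, by \eqref{eq:keep},
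$$
|\eta_i|\leq\la L|\eta|+2\la L^2=L^{-2}|\eta|+2L^{-1}.
$$
As $L$ is large, it follows that $|\xi|_\infty\leq R$ and $|\xi_i|\leq\frac12+\frac1{2L}|\xi|_\infty$. Thus $\xi\in\Gamma_i$. The spectrum $[-1,1]^d$ of $w_1$ also lies in $\Gamma_i$. So $f_i$ has spectrum in $\Gamma_i$.

\emph{Integral.} By Lemma \ref{slab}(ii), each pair contributes $O(RL)$ to $\int F_i$, and it contributes nothing unless $\la|a|\leq1/R$. The latter condition forces $|y-y'|\lesssim L^{d+3}/R$. From \eqref{eq:Frost} and \eqref{eq:sandwich} we get
$$
\|f_i\|_1\lesssim RL\,(L^{d+3}/R)^\al+R^{-d}\lesssim L^{O(1)}R^{1-\al}.
$$

Now suppose that $x(z)\in Q$ and $\min_i\ce_{B\cap\tau_i}(x(z))\geq\be$. Then $\chi(z)\gtrsim1$, so $\min_if_i(z)\gtrsim\be$ by \eqref{eq:sandwich}. By Proposition \ref{LWcone}, all such $z$ are covered by
$$
\lesssim L^{O(1)}\be^{-\frac d{d-1}}R^{\,d+(1-\al)\frac d{d-1}}
$$
cubes of side $1/R$. The image of each cube under $z\mapsto x(z)$ has diameter $\lesssim1/R$, and so has mass $\lesssim R^{-\al}$. Since $d+(1-\al)\frac d{d-1}-\al=-\sigma$, the proposition follows.
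\end{proof}

\subsection{The narrow case}

Take $\be=\ell^{2d}L^{-4}$. Call $\tau\in\cq$ \emph{heavy} for a pin $x$ if $\ce_{B\cap\tau}(x)\geq\be$. Call $x\in Q\in\cq$ \emph{broad} if it has $d$ heavy cubes that are transversal from $Q$, and \emph{narrow} otherwise.

There are $L^{O(1)}$ choices of $Q,\tau_1,\dots,\tau_d$, and $\be^{-1}=L^{O(1)}$. By Proposition \ref{broad}, the broad pins have total mass $\lesssim L^{O(1)}R^{-\sigma}=L^{O(1)-m\sigma}$. This is at most $L^{-2}$ once $m$ is large. By \eqref{eq:min}, the broad pins contribute $O(L^{-2})$ to the right side of \eqref{eq:pin}.

Let $x\in Q$ be narrow. We claim that its heavy cubes lie in a single $L^{-1}$-plate. We may assume that the set $V=\{c_Q-c_\tau:\tau\text{ is heavy for }x\}$ is nonempty. Choose $v_1,\dots,v_d\in V$ in turn, allowing repetitions, so that $v_j$ maximizes the distance $h_j$ to the span of $v_1,\dots,v_{j-1}$. Then $h_1\geq\dots\geq h_d$ and
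$$
h_1\cdots h_d=|\det(v_1,\dots,v_d)|<(2L)^{-d}.
$$
Thus $h_d<1/(2L)$, and all of $V$ lies within $1/(2L)$ of a hyperplane containing $0,v_1,\dots,v_{d-1}$. The cubes have diameter less than $1/(2L)$, so the claim follows.

Write $u_B=\sum_{\tau\in\cq}u_{B\cap\tau}$. Apply the first bound in \eqref{eq:min} to the heavy cubes and the second bound to the others. For every narrow $x$ this gives
$$
\|u_B(x,\cdot)\|_{L^1(I)}\lesssim\sum_{\tau\text{ heavy}}\mu(B\cap\tau)+\ell^{-d}\be^{1/2}\leq p_L(B)+L^{-2}.
$$
Integrating over the narrow pins in $A$ and using \eqref{eq:pin} proves Theorem \ref{general}. This also completes the proof of Theorem \ref{Falc}. \qed

\subsection{Comparison of tools} \label{subsec:compare}

The proof in \cite{DGOWWZ} combines polynomial partitioning, an induction on dimension and refined Strichartz estimates, which rest on the decoupling theorem of Bourgain and Demeter \cite{BD}. The proof in \cite{DZ} dispenses with polynomial partitioning. It treats the broad part by multilinear restriction theory, and the narrow part by decoupling, parabolic rescaling and induction on scales. Both papers then pass to distances through Mattila's method.

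The proofs of the full conjecture in \cite{ILLLR, BIY}, which follow \cite{OAI}, give a stronger theorem than ours. They use regularization of the measure, direction cutoffs at many scales, stationary phase and a descent on intervals of scales. They also rely on Ren's radial projection theorem \cite{Ren} or, in odd dimensions, on a planar incidence theorem.

Here the only iteration is the $m$-fold use of \eqref{eq:LW} in Proposition \ref{LWcone}, together with the greedy selection in Lemma \ref{tele}. The saving comes from asking for a density in $L^1$ instead of $L^2$. The narrow term $\mu(A)p_L(B)$ need not decay like any power of $L$, and its sum over the scales may diverge. But Theorem \ref{thin} lets us subtract the mass that is still flat at scale $R^{-1}$, and the differences that remain are summable for every measure satisfying \eqref{eq:Frost}.

\end{document}
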